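\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vin}{\varphi^{\mathrm{in}}}
\newcommand{\vout}{\varphi^{\mathrm{out}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Pf}{Pf}

\title[The Ising field in Gaussian noise]{Planar Ising magnetization field in Gaussian noise.\\ A sharp transition from exact recovery to Gaussianity}
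\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi$ be the scaling limit of the critical planar Ising magnetization, and let $\Gamma$ be an independent Gaussian field with covariance $|x-y|^{-2\Delta}$. We show that $\Phi+\Gamma$ has an all-or-nothing transition at $\Delta=5/12$. For $\Delta\le 5/12$, one sample of $\Phi+\Gamma$ in an open set determines $\Phi$ there exactly. For $\Delta>5/12$, the law of $\Phi+\Gamma$ in any bounded open set is equivalent to a Gaussian law, with finite relative entropy, and no nontrivial event of $\Phi$ can be decided from it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Camia, Garban and Newman \cite{CGN1} proved that the renormalized magnetization of the critical planar Ising model converges to a conformally covariant random distribution $\Phi$. Its moments are given by the correlation functions of Chelkak, Hongler and Izyurov \cite{CHI15} and Dub\'edat \cite{Dub}. Much has since been learned about this field: its tails and near-critical perturbation \cite{CGN2,CJN}, its regularity \cite{FM}, a coupling with the Gaussian free field \cite{AHL}, and the fact that it carries the same information as the spin interfaces \cite{CGS,HX}.

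A central feature of $\Phi$ is that it is not Gaussian. In constructive field theory, a non-Gaussian field is usually described by comparison with a Gaussian one, in the best case through a density $e^{-V}$. That is natural for models which become free at short distances. The field $\Phi$, however, is scale invariant, and is equally far from Gaussian at every scale. The renormalization group in the form of Wilson and Polchinski \cite{Pol} suggests a remedy. Up to a linear change of variables, its effective interaction is minus the logarithm of a density for the field \emph{plus an independent Gaussian noise}. How much noise is needed for such a density to exist, and what happens when there is too little?

For white noise the density exists. It is the partition function of the continuum random field Ising model of Caravenna, Sun and Zygouras \cite{CSZ}, a fact used by Bowditch and Sun \cite{BS} and by Huang and Xia \cite{HX}. But white noise has scaling dimension $1$, and $\Phi$ has dimension $1/8$. We answer both questions for all the fractional Gaussian fields in between. The density exists exactly when the dimension of the noise exceeds $5/12$. When it fails to exist, the noise hides nothing at all: $\Phi$ can be computed from the sum.

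The problem of separating a signal exactly from an independent noise goes back at least to Furstenberg \cite{Fur}; see Lev, Peled and Peres \cite{LPP} for Gaussian noise. In field theory, the closest results concern singularity. Barashkov and Gubinelli \cite{BG}, Oh, Okamoto and Tolomeo \cite{OOT}, and Hairer, Kusuoka and Nagoji \cite{HKN} distinguish interacting fields from free ones by renormalized polynomials of a mollified field. Garban and Kupiainen \cite{GK} prove singularity for the near-critical Ising model and for hierarchical fields. The recovery half of our theorem uses a cubic statistic of the same kind as in \cite{HKN}, and its proof is short. Most of the paper is devoted to the converse, which says that when this statistic fails, every measurable procedure fails.

\subsection{Definitions and main results}

Let $\sigma$ be the infinite-volume critical Ising model on $a\Z^2$, and put
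\[
\Phi^a(f):=c_*\,a^{15/8}\sum_{x\in a\Z^2}f(x)\sigma_x .
\]
By \cite{CGN1,CHI15}, for a suitable $c_*$ and continuous compactly supported test functions, these variables converge jointly, in law and in moments, as $a\searrow0$. The limit $\Phi$ is symmetric, and its even moments are obtained by integrating
\begin{equation}\label{e.Sn}
S_n(z_1,\dots,z_n)=\Bigl(2^{-n/2}\sum_{\substack{q\in\{\pm1\}^n\\ q_1+\dots+q_n=0}}\ \prod_{j<k}|z_j-z_k|^{q_jq_k/2}\Bigr)^{1/2}.
\end{equation}
In particular its covariance is $|x-y|^{-1/4}$.

\begin{definition}
Let $0<\Delta<1$, and let $\Gamma$ be a centered Gaussian field, independent of $\Phi$, whose covariance is a positive multiple of $|x-y|^{-2\Delta}$. The \emph{noisy magnetization field} is $Y:=\Phi+\Gamma$. We write $\bar Y$ for the centered Gaussian field with the same covariance as $Y$. For an open set $U$, we write $Y_U:=(Y(f))_{f\in C_c^\infty(U)}$, and similarly for other fields.
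\end{definition}

\begin{theorem}\label{th.main}
Let $U\subset\R^2$ be nonempty, open and bounded.
\begin{enumerate}
\item[(i)] If $\Delta\le5/12$, then $\Phi_U$ is almost surely a measurable function of $Y_U$. The laws of $Y_U$ and $\bar Y_U$ are mutually singular.
\item[(ii)] If $\Delta>5/12$, then the laws of $Y_U$ and $\bar Y_U$ are mutually absolutely continuous, and the first has finite relative entropy with respect to the second. Any event of $\Phi$ that coincides almost surely with an event of $Y_U$ has probability $0$ or $1$.
\end{enumerate}
\end{theorem}

Part (i) includes the range $1/8<\Delta\le5/12$, where the noise is rougher than $\Phi$ and overwhelms it at small scales. It is a purely non-Gaussian effect. The zero--one argument of Section~\ref{ss.reduction} shows that a Gaussian field with the covariance of $\Phi$ could not be recovered for any $\Delta$.

\begin{remark}
Here is the heuristic behind the number $5/12$. At scale $\ell$, the ratio of signal to noise is $\rho=\ell^{\Delta-1/8}$. A product of three normalized fluctuations of $\Phi$ at scale $\ell$ is odd under spin flip, so the macroscopic magnetization biases it by an amount of order $\ell^{1/8}$. Seen through the noise, the bias is $\rho^3\ell^{1/8}$. There are $\ell^{-2}$ samples at this scale, so the bias should be detectable exactly when the sum of $\rho^6\ell^{-7/4}$ over dyadic scales diverges. This happens for $\Delta-1/8\le7/24$.
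\end{remark}

\subsection{Brief outline of the proofs}

\subsubsection{Recovery}
In Section~\ref{s.recovery}, we deduce from \eqref{e.Sn} that a rescaled cube of the high frequencies of $\Phi$ converges to a nonzero multiple of $\Phi$. The contribution of the noise to the same statistic tends weakly to zero when $\Delta\le5/12$.

\subsubsection{Equivalence with a Gaussian field}
In Section~\ref{s.gauss}, we replace $Y$ by noisy observations of the wavelet coefficients of $\Phi$. The relative entropy then measures how far the conditional means of these coefficients are from being linear in the observations. Near the threshold, the likelihood of the observations at scale $\ell$ has fluctuations that diverge as $\ell\searrow0$, so one cannot expand it globally.

We use an induction on scales instead. Its hypothesis is that the observations say little about what happens inside a small square, once the spins outside are known. This implies that odd and even observables forget boundary conditions at essentially their usual rates. It follows that conditional means are nearly linear, and that conditional covariance matrices have small norm. The last bound gives back the hypothesis at a larger scale.

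The observations are revealed continuously, as in Eldan's stochastic localization \cite{Eld,EM}. The properties of the Ising model that we need are proved in Appendix~\ref{app}.

\section{Recovery of $\Phi$ using a cubic statistic}\label{s.recovery}

\subsection{Fusion of three spins}

Write $z_{jk}=z_j-z_k$, and define the locally integrable function
\[
K(z_1,z_2,z_3):=\frac{(|z_{12}|+|z_{13}|+|z_{23}|)^{1/2}}{\sqrt2\,|z_{12}z_{13}z_{23}|^{1/4}} .
\]
For real $z_1<z_2<z_3$ it equals $(z_{21}^{-1}+z_{32}^{-1})^{1/4}$, whose expansion for small $z_{21}$ begins with $z_{21}^{-1/4}+\frac14z_{21}^{3/4}z_{32}^{-1}$. Hence $\partial_1\partial_2\partial_3K$, with derivatives in the horizontal direction, does not vanish identically. Taking horizontal derivatives of bump functions, we find smooth $\chi^1,\chi^2,\chi^3$ with zero integral, supported in the unit disc, such that
\[
c_0:=\int K(z)\,\chi^1(z_1)\chi^2(z_2)\chi^3(z_3)\,dz\ne0 .
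\]
Put $\chi_{x,\ell}(z)=\ell^{-2}\chi((z-x)/\ell)$. Fix $f\in C_c^\infty(U)$. For a distribution $X$, let
\[
Q_\ell(X):=\ell^{1/4}\int f(x)\,X(\chi^1_{x,\ell})X(\chi^2_{x,\ell})X(\chi^3_{x,\ell})\,dx .
\]
For small $\ell$ this is a function of $X_U$.

\begin{lemma}\label{l.fusion}
As $\ell\searrow0$, $Q_\ell(\Phi)\to c_0\Phi(f)$ in $L^2$.
\end{lemma}

\begin{proof}
Let $z,z'$ be triples in the unit disc, and write $x+\ell z$ for $(x+\ell z_j)_{j\le3}$. In the sum \eqref{e.Sn}, a triple of total charge $\pm1$ contributes a factor of order $\ell^{-1/2}$, and a triple of total charge $\pm3$ a factor of order $\ell^{3/2}$. Collecting the leading terms gives, for $x\ne x'$,
\begin{align*}
\ell^{1/4}S_4(x+\ell z,x')&\longrightarrow K(z)\,|x-x'|^{-1/4},\\
\ell^{1/2}S_6(x+\ell z,x'+\ell z')&\longrightarrow K(z)K(z')\,|x-x'|^{-1/4}.
\end{align*}
When $|x-x'|\ge4\ell$, the same formula bounds each left side by a constant times the right side. By scale invariance, $\Phi(\chi^m_{x,\ell})$ has $L^p$ norms $O(\ell^{-1/8})$. So, by H\"older's inequality, the region $|x-x'|<4\ell$ contributes $O(\ell^{7/4})$ to $\E[Q_\ell(\Phi)^2]$ and to $\E[Q_\ell(\Phi)\Phi(f)]$. By dominated convergence, these two expectations tend to $c_0^2\,\E[\Phi(f)^2]$ and $c_0\,\E[\Phi(f)^2]$.
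\end{proof}

\subsection{The contribution of the noise (proof of Theorem~\ref{th.main}(i))}

Assume $\Delta\le5/12$. Expand $Q_\ell(\Phi+\Gamma)$, and write each product of values of $\Gamma$ in terms of Wick products.

A term with a contraction is a constant times $\ell^{1/4-2\Delta}X(f*\chi^m_{0,\ell})$, with $X=\Phi$ or $\Gamma$. Since $\chi^m$ has zero integral, $f*\chi^m_{0,\ell}=O(\ell)$ uniformly. So this term tends to $0$ in $L^2$.

Each remaining term other than $Q_\ell(\Phi)$ has a Wick product of $n\in\{1,2,3\}$ factors $\Gamma$, and $3-n$ factors $\Phi$. The vanishing of the integrals also gives
\[
\bigl|\E[\Gamma(\chi^m_{x,\ell})\Gamma(\chi^{m'}_{x',\ell})]\bigr|\le C\ell^{-2\Delta}(1+|x-x'|/\ell)^{-2-2\Delta}.
\]
The second moment of such a term is therefore at most $C\ell^{1/2}\ell^{-(3-n)/4}\ell^{2-2n\Delta}$. This tends to $0$ for $n=1,2$. For $n=3$ it is $C\ell^{5/2-6\Delta}$, which is bounded.

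The term with $n=3$ tends to $0$ weakly. Indeed, for fixed $\ell'$, the covariances of $\Gamma(\chi^m_{x,\ell})$ and $\Gamma(\chi^{m'}_{x',\ell'})$ are bounded uniformly in $\ell$. So the covariance of the terms at scales $\ell$ and $\ell'$ is $O(\ell^{1/4})$.

Thus $Q_\ell(Y)\to c_0\Phi(f)$ weakly in $L^2$. The same estimates, applied to the Gaussian field $\bar Y$, give $Q_\ell(\bar Y)\to0$ weakly. By Mazur's lemma, a common sequence of convex combinations of the $Q_\ell$ converges strongly for both fields, and a subsequence converges almost surely. We obtain a measurable function $Q^f$ with
\[
Q^f(Y_U)=c_0\Phi(f)\quad\text{and}\quad Q^f(\bar Y_U)=0\qquad\text{a.s.}
\]
Letting $f$ range over a countable dense set proves the first assertion.

Singularity follows once we know that $\Phi_U\ne0$ a.s. The events that $\Phi$ vanishes on concentric discs are nested, and have the same probability by scale invariance. So each coincides a.s.\ with $\{\Phi=0\}$. The mixing estimate \eqref{B2} below passes to the limit. Applied to two distant discs, it gives $\P[\Phi=0]=\P[\Phi=0]^2$. This probability is not $1$, so it is $0$. \qed

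\section{Equivalence with a Gaussian field using wavelet observations}\label{s.gauss}

\subsection{Reduction to an estimate on conditional means}\label{ss.reduction}

Assume $\Delta>5/12$. Fix $b$ with
\[
\tfrac7{24}<b<\min\bigl(\tfrac13,\Delta-\tfrac18\bigr),\qquad\text{and put}\qquad \gamma:=\tfrac12\min\bigl(2b-\tfrac12,\ 6b-\tfrac74\bigr)>0 .
\]
Let $\eps\in(0,\gamma)$ be small. Given a scale $\ell$, we write
\[
T:=\ell^{-\eps},
\]
and $T^*$ stands for $T$ raised to a numerical constant that does not depend on $\eps$. Finitely many such constants occur. We choose $\eps$, depending only on $b$, so that $T^*\le\ell^{-\gamma/2}$ for all of them.

Let $(e_i)$ be an orthonormal basis of $L^2(\R^2)$ made of compactly supported $C^2$ scaling functions at level $0$ and wavelets at levels $j\ge0$ (see \cite{Mey}). We take the wavelets orthogonal to all polynomials of degree at most $2/\eps$. An element of level $j(i)$ has a center $x_i\in2^{-j(i)}\Z^2$ and a \emph{size} $\ell_i=L2^{-j(i)}$, where the constant $L$ is such that $e_i$ is supported in the square
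\[
\Lambda(x_i,\ell_i),\qquad \Lambda(x,r):=x+[-r,r]^2 .
\]
A square $\Lambda(x,r)$ meets $O((1+r/u)^2)$ elements of size $u$. We normalize by $\psi_i:=2^{7j(i)/8}e_i$, so that $|\psi_i|\le C\ell_i^{-15/8}$.

\begin{definition}
Let $I$ be a finite set of wavelets of size at most $1$, let $a$ be a small power of $2$, and put $\varphi_i:=\Phi^a(\psi_i)$. A \emph{design} is a family $(\rho_i)_{i\in I}$ with $0\le\rho_i\le\ell_i^b$. Its \emph{observations} are $y=(y_i)_{i\in I}$, where
\[
y_i:=\rho_i\varphi_i+g_i
\]
and the $g_i$ are standard Gaussians, independent of each other and of the spins. It is an \emph{$\ell$-design} if $\rho_i=0$ whenever $\ell_i<\ell$.
\end{definition}

Constants $C,c$ may depend on $b$, $\eps$ and the basis. They never depend on $I$, on $a$, on the design or on the scales. The mesh is always taken small enough in terms of $I$. Wavelets with $\rho_i=0$ are ignored in all sums.

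\begin{proposition}\label{pr.linear}
There is $\ell_0>0$ with the following property. For every $\ell\le\ell_0$, every $\ell$-design and every $i\in I$ of size $\ell$, there is a linear function $L_i$ such that
\[
\E\bigl[(\E[\varphi_i\mid y]-L_i(y))^2\bigr]\le C\ell^{4b+1/4-\gamma}.
\]
\end{proposition}

We first show that this proposition gives the theorem.

\begin{proof}[Proof of Theorem~\ref{th.main}(ii)]
For a centered random vector $y$, let $\D(y)$ be the relative entropy of its law with respect to the Gaussian law with the same covariance. Suppose that $y_i=\rho_i\varphi_i+g_i$, with $\varphi$ any centered square-integrable vector. Then $\D(y)$ is the mutual information between input and output for a Gaussian input with the covariance of $\varphi$, minus the same quantity for the input $\varphi$. By Guo, Shamai and Verd\'u \cite{GSV}, the derivative of the mutual information in $\rho_i^2$ is $\frac12\E[\Var(\varphi_i\mid y)]$. For a Gaussian input this is half the mean square error of the best linear estimate. Subtracting,
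\begin{equation}\label{e.immse}
\frac{\partial\D(y)}{\partial(\rho_i^2)}=\frac12\min_{L\text{ linear}}\E\bigl[(\E[\varphi_i\mid y]-L(y))^2\bigr].
\end{equation}

Let $I$ consist of wavelets of size at most $\ell_0$ that meet $U$. Raise any design from zero, one size at a time, beginning with the largest. Proposition~\ref{pr.linear} gives
\begin{equation}\label{e.entropy}
\D(y)\le C_U\sum_{\ell}\ell^{-2}\,\ell^{2b}\,\ell^{4b+1/4-\gamma}\le C_U\sum_\ell\ell^{\gamma}\le C_U' .
\end{equation}
Relative entropy is jointly lower semicontinuous, so \eqref{e.entropy} also holds with $\Phi$ in place of $\Phi^a$.

The wavelet characterization of Sobolev spaces \cite{Mey} gives $c>0$ with
\[
c^2\sum_i2^{-2(1-\Delta)j(i)}\langle f,e_i\rangle^2\le\Var\Gamma(f)\qquad\text{for all }f\in C_c^\infty(U).
\]
Hence, in the sense of finite-dimensional distributions,
\begin{equation}\label{e.degrade}
Y(f)=\sum_i c\,2^{-(1-\Delta)j(i)}\langle f,e_i\rangle\,y_i+\Gamma'(f),\qquad y_i=\rho_i\Phi(\psi_i)+g_i .
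\end{equation}
Here $\rho_i=c^{-1}2^{-(\Delta-1/8)j(i)}$, the process $\Gamma'$ is Gaussian and independent of everything else, and the sum runs over the elements meeting $U$ and converges in $L^2$. Replacing $\Phi$ by a Gaussian field with the same covariance turns \eqref{e.degrade} into a representation of $\bar Y$.

Since $b<\Delta-1/8$, all but finitely many of these indices are wavelets with $\ell_i\le\ell_0$ and $\rho_i\le\ell_i^b$. Raise the exceptional coordinates last. By \eqref{e.immse}, each adds at most $\frac12\rho_i^2\,\E[\Phi(\psi_i)^2]$ to $\D$. So $\D$ is bounded over all finite subfamilies of $(y_i)$. By the data processing inequality and lower semicontinuity, it is bounded over all finite-dimensional marginals of $Y_U$. The law $\mu$ of $Y_U$ thus has finite relative entropy with respect to the law $\bar\mu$ of $\bar Y_U$. In particular $\mu\ll\bar\mu$.

Every $h\in C_c^\infty(\R^2)$ lies in the Cameron--Martin space of $\Gamma$, so both $\mu$ and $\bar\mu$ are equivalent to their translates by $h$. These functions are dense in the Cameron--Martin space of $\bar Y$, which is a weighted $L^2$ space in Fourier variables. A set that is $\bar\mu$-a.s.\ invariant under all these translations therefore has $\bar\mu$-measure $0$ or $1$ \cite[Section~2.5]{Bog}. Applying this to $\{d\mu/d\bar\mu>0\}$ gives $\bar\mu\ll\mu$.

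Finally, suppose that an event of $\Phi$ coincides a.s.\ with $\{Y_U\in A\}$. The pairs $(\Phi,\Gamma)$ and $(\Phi,\Gamma+h)$ have equivalent laws, so it also coincides a.s.\ with $\{(Y+h)_U\in A\}$. Then $A$ is a.s.\ invariant, and the event is trivial.
\end{proof}

\subsection{Setup for the proof of Proposition~\ref{pr.linear}}

\subsubsection{Estimates for the Ising model}

Let $\F(x,r)$ be the $\sigma$-field of the spins outside $\Lambda(x,r)$. When the center is fixed, we write $\Lambda_r$ and $\F_r$. Call $f$ \emph{normalized in $\Lambda_r$} if it vanishes outside $\Lambda_r$ and $|f|\le r^{-15/8}$.

\begin{proposition}\label{pr.ising}
Let $f,g$ be normalized in $\Lambda_r$, and let $G$ be a function of the spins in $\Lambda_r$. Then, for $a\le r$,
\begin{align}
\E[e^{\lambda|\Phi^a(f)|}\mid\F_r]&\le C_\lambda&&(\lambda>0),\label{B1}\\
|\E[G\mid\F_R]-\E[G]|&\le C(r/R)^{1/8}\,\E|G|&&(R\ge2r).\label{B2}
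\end{align}
Moreover, for any given $r$, $R$, $K$ and wavelet $k$, and all small enough $a$,
\begin{align}
|\E[\Phi^a(f)\Phi^a(g)\mid\F_R]-\E[\Phi^a(f)\Phi^a(g)]|&\le Cr/R&&(R\ge r),\label{B3}\\
|\E[\varphi_k\mid\F(x_k,K\ell_k)]|&\le CK^{-1/\eps}&&(K\ge1).\label{B4}
\end{align}
\end{proposition}

The proof is in Appendix~\ref{app}. For a given $I$, we use \eqref{B3} and \eqref{B4} for finitely many squares only.

When a square $\Lambda_r$ has been specified, we split $\varphi_k=\vin_k+\vout_k$ into the contributions of the spins inside and outside it, and put
\[
\theta_k:=(r/\ell_k)^{15/8}.
\]
By \eqref{B1}, the variables $\varphi_k$, $\vout_k$ and $\vin_k/\theta_k$ have bounded exponential moments. The conditional law of the spins given $y$ and $\F_r$ is their conditional law given $\F_r$, reweighted by $e^H$, where
\begin{equation}\label{e.H}
H=\sum_k\Bigl(\rho_k\tilde y_k\vin_k-\tfrac12\rho_k^2(\vin_k)^2\Bigr),\qquad\tilde y_k:=y_k-\rho_k\vout_k .
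\end{equation}
Only wavelets meeting $\Lambda_r$ appear in this sum.

\subsubsection{Bounds with high probability}

Given scales $\ell\le s\le1$, we write $X\prec\theta$ if
\[
\P[\,|X|>C\theta\,]\le C\ell^{-C}\exp(-cs^{-\eps}).
\]
This adapts a notation from random matrix theory \cite{EKY}. For example, $\varphi_k$, $y_k$, $\tilde y_k$ and $\vin_k/\theta_k$ are all $\prec T$.

In every use, $\theta\ge\ell^{C}$ and the $L^p$ norms of $X$ are at most $C_p\ell^{-C}$. The relation is preserved by products, and by sums and maxima of polynomially many terms. It is also preserved by conditional expectations and by averages over a parameter. Indeed, the exceptional event contributes a variable whose mean is at most $\|X\|_2$ times the square root of its probability, and Markov's inequality applies.

\subsubsection{Revealing observations}

Take a design and a set $B\subset I$, and switch $B$ off by setting its coordinates to zero. We \emph{reveal} $B$ in stages, one size at a time, from the largest to the smallest. In the stage of size $u$, we observe $v\rho_k\varphi_k+W_k(v)$ for $0\le v\le1$ and $k\in B$ of size $u$, where the $W_k$ are independent Brownian motions. The value at time $v$ is a sufficient statistic. So the information available at any moment is that of the observations $y'$ of an intermediate design, with coordinates $\sqrt v\rho_k$ in the current stage.

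Let $F$ be a bounded function of the spins and $\F$ a $\sigma$-field of spins. By Bayes' and It\^o's formulas, $\E[F\mid y',\F]$ is a continuous martingale, and its quadratic variation grows at the rate
\begin{equation}\label{e.rate}
\sum_{k\in B:\ \ell_k=u}\rho_k^2\,\Cov(F,\varphi_k\mid y',\F)^2 .
\end{equation}
The total increment $Z$ and the total quadratic variation $V$ satisfy
\begin{equation}\label{e.expmart}
\P[\,|Z|>z,\ V\le w\,]\le2e^{-z^2/(2w)} .
\end{equation}
In particular, $V\prec w$ implies $Z\prec T\sqrt w$.

\subsubsection{The induction hypothesis}

Let $\ell_{\min}$ be the smallest size in $I$. For $R\ge\ell_{\min}$, consider the following statement.

\medskip\noindent
$(P_R)$ \emph{For every design, every $x$, and every function $F$ of the spins with $|F|\le1$ and $\E[F\mid\F(x,R/8)]=0$,}
\[
\P\bigl[\,|\E[F\mid y,\F(x,R)]|>R^{1/4}\bigr]\le\exp(-R^{-\eps}).
\]

\begin{proposition}\label{pr.P}
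There is $R_0>0$, independent of $I$, such that $(P_R)$ holds for $\ell_{\min}\le R\le R_0$.
\end{proposition}

In Sections~\ref{ss.oddeven}--\ref{ss.cov}, we fix a size $\ell\ge\ell_{\min}$, smaller than a constant, and a scale $s$, and we assume that
\begin{equation}\label{e.standing}
2T\ell\le s\le T^{-100},\qquad (P_R)\text{ holds for all }R\in[\ell,s].
\end{equation}
All designs in those sections are $\ell$-designs. By truncation, \eqref{e.standing} implies that for a function $X\prec\theta$ of the spins and $R\in[\ell,s]$,
\begin{equation}\label{e.Ptrunc}
\E\bigl[X-\E[X\mid\F(x,R/8)]\bigm| y,\F(x,R)\bigr]\prec\theta R^{1/4}.
\end{equation}

\subsection{Odd and even observables}\label{ss.oddeven}

The first lemma says that the exponent $1/8$ survives the observations. We will apply it to functions that are odd under spin flip, whose mean is zero.

\begin{lemma}\label{l.odd}
Let $r\ge\ell$ and $d\le s$. If $X\prec\theta$ is a function of the spins in $\Lambda_r$, then
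\[
\E[X\mid y,\F_d]-\E[X]\prec\theta\,(r/d)^{1/8}.
\]
\end{lemma}

\begin{proof}
We may assume that $d\ge8r$ and, after truncating, that $|X|\le1=\theta$. Let $M_t=\E[X\mid\F_t]$, and let $t_*\in(d/16,d/8]$ be of the form $2^nr$. Then
\[
X-\E[X]=(X-M_r)+\sum_{t=r,2r,\dots,t_*/2}(M_t-M_{2t})+(M_{t_*}-\E[X]).
\]
By \eqref{B2}, $|M_t-\E[X]|\le C(r/t)^{1/8}$, which bounds the last term. Apply $(P_{8r})$ to the first term, and $(P_{16t})$ to $M_t-M_{2t}$. Their conditional expectations given $y$ and $\F_d$ add up to a quantity $\prec\sum_t(r/t)^{1/8}t^{1/4}\le Cr^{1/8}$.
\end{proof}

A quadratic observable is even. It can feel the magnetization only through an observation, which costs a factor $\ell^b$.

\begin{lemma}\label{l.even}
Let $r=T\ell\le d\le s$, let $f,g$ be normalized in $\Lambda_r$, and put $M_t=\E[\Phi^a(f)\Phi^a(g)\mid\F_t]$. Then
\[
\E[M_r\mid y,\F_d]-\E[M_r]\prec T^*\bigl(\ell/d+\ell^b(\ell/d)^{1/8}\bigr).
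\]
\end{lemma}

\begin{proof}
We may again assume $d\ge8r$. Telescope $M_r-\E[M_r]$ as above. By \eqref{B3}, the last term is $O(T\ell/d)$. There are $O(\log(1/\ell))$ other terms, so it suffices to show that $D:=M_t-M_{2t}$ satisfies
\begin{equation}\label{e.Dgoal}
\E[D\mid y,\F_d]\prec T^*\ell^b(\ell/d)^{1/8}\qquad(r\le t\le d/16).
\end{equation}
The function $D$ is even, and $|D|\le\delta:=CT\ell/t$. By the Markov property, it depends only on the spins adjacent to the two contours $\partial\Lambda_t$ and $\partial\Lambda_{2t}$.

Let $B$ be the set of wavelets meeting $\Lambda_{2t}$. Since $\E[D\mid\F_{2t}]=0$, the conditional expectation in \eqref{e.Dgoal} vanishes when $B$ is switched off. We reveal $B$ and bound $c_k:=\Cov(D,\varphi_k\mid y',\F_d)$ for a wavelet $k$ of size $u$ during its stage.

\smallskip\emph{(1) $u<t$, and $x_k$ is within distance $9Tu$ of a contour.} There are $O(Tt/u)$ such wavelets. Both $D\varphi_k$ and $\varphi_k$ are odd functions of the spins in $\Lambda_{5t}$. Lemma~\ref{l.odd} gives $c_k\prec\delta T(t/d)^{1/8}$.

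\smallskip\emph{(2) $u<t$, and $x_k$ is farther from both contours.} There are $O(t^2/u^2)$ such wavelets. The square $\Lambda(x_k,8Tu)$ lies in $\Lambda_{2t}$, and $D$ does not depend on the spins in it. So in $c_k$ we may replace $\varphi_k$ by $\E[\varphi_k\mid y',\F(x_k,8Tu)]$. By \eqref{B4}, $\E[\varphi_k\mid\F(x_k,Tu)]=O(\ell)$. Hence \eqref{e.Ptrunc} gives $c_k\prec\delta T^2u^{1/4}$.

\smallskip\emph{(3) $u\ge t$.} There are $O(1)$ such wavelets. Split $\varphi_k$ with respect to $\Lambda_{2t}$. As in (1), $\vin_k$ contributes a term $\prec\delta T(t/u)^{15/8}(t/d)^{1/8}$ to $c_k$. In the contribution of $\vout_k$, we may replace $D$ by $\E[D\mid y',\F_{2t}]$. At this stage, the revealed wavelets of $B$ have sizes $u'\ge u$. Use \eqref{e.rate} with $\F=\F_{2t}$, for which only the inner parts matter. It gives
\[
\E[D\mid y',\F_{2t}]\prec\delta T^2\Bigl(\sum_{u'\ge u}u'^{\,2b}(t/u')^{15/4}\Bigr)^{1/2}\le C\delta T^2u^b(t/u)^{15/8}.
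\]
Thus $c_k\prec\delta T^3(t/u)^{15/8}\bigl((t/d)^{1/8}+u^b\bigr)$.

\smallskip
Insert these bounds in \eqref{e.rate}. Since $b<1/3$, the sums over $u$ are dominated by $u=\ell$ in cases (1) and (2), and by $u\approx t$ in case (3). Using also $t^{2b}\le(t/d)^{1/4}$, we find that the total quadratic variation is
\[
\prec T^*\frac{\ell^2}{t^2}\Bigl[\ell^{2b}\,\frac t\ell\Bigl(\frac td\Bigr)^{1/4}+\ell^{2b+1/2}\,\frac{t^2}{\ell^2}+t^{2b}\Bigl(\frac td\Bigr)^{1/4}\Bigr]\le CT^*\ell^{2b}\Bigl(\frac\ell d\Bigr)^{1/4}.
\]
Now \eqref{e.expmart} gives \eqref{e.Dgoal}.
\end{proof}

\subsection{The conditional mean of a wavelet coefficient}

\begin{lemma}\label{l.mean}
For each $i$ of size $\ell$, there is a linear function $L_i$, depending on the design, such that for $T\ell\le d\le s$,
\[
\E[\varphi_i\mid y,\F(x_i,d)]-L_i(y)\prec\lambda(d):=T^*\bigl(\ell^b\,\ell/d+\ell^{2b}(\ell/d)^{1/8}\bigr).
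\]
\end{lemma}

\begin{proof}
Center all squares at $x_i$, put $r=T\ell$, and split with respect to $\Lambda_r$. Sums run over the wavelets meeting $\Lambda_r$. As their sizes are at least $\ell$,
\begin{equation}\label{e.sums}
\sum_k\rho_k\theta_k\le CT^4\ell^b,\qquad\sum_k\rho_k^2\theta_k\Bigl(\frac{r+\ell_k}{\ell}\Bigr)^{1/8}\le CT^*\ell^{2b}.
\end{equation}
Let $\langle\cdot\rangle$ be the average over the spins in $\Lambda_r$ given $\F_r$, with $y$ held fixed. Semicolons denote cumulants. Write \eqref{e.H} as $H=H_1-H_2$, where $H_1$ is linear in the spins and $H_2\ge0$.

Put $\eta=\sum_k\rho_k\theta_k(1+|\tilde y_k|)$, so that $\eta\prec T^5\ell^b$. When $\eta\le1$, \eqref{B1} shows that under $\langle\cdot\rangle$ the variables $e^{|H_1|}$, $H_1/\eta$, $H_2/\eta^2$ and $\varphi_i/T^2$ have bounded moments of every order. Moreover $\langle e^{vH}\rangle\ge c$ for $0\le v\le1$, by Jensen's inequality. Taylor's formula for $v\mapsto\langle\varphi_ie^{vH}\rangle/\langle e^{vH}\rangle$ gives
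\[
\E[\varphi_i\mid y,\F_r]=\langle\varphi_i\rangle+\langle\varphi_i;H_1\rangle-\langle\varphi_i;H_2\rangle+\tfrac12\langle\varphi_i;H_1;H_1\rangle+O(T^2\eta^3).
\]
By \eqref{B4}, $\langle\varphi_i\rangle=O(\ell)$. Substitute $\tilde y_k=y_k-\rho_k\vout_k$ and use \eqref{e.sums}. Up to an error $\prec T^*\ell^{3b}$, we get
\begin{align*}
\E[\varphi_i\mid y,\F_r]={}&\sum_k\rho_ky_k\langle\varphi_i\vin_k\rangle+\frac12\sum_{k,m}\rho_k\rho_my_ky_m\langle\varphi_i;\vin_k;\vin_m\rangle\\
&-\sum_k\rho_k^2\Bigl(\vout_k\langle\varphi_i;\vin_k\rangle+\tfrac12\langle\varphi_i;(\vin_k)^2\rangle\Bigr).
\end{align*}
The error is at most $\lambda(d)$, because $b>1/8$.

Now condition on $y$ and $\F_d$, and set
\[
L_i(y):=\sum_k\rho_ky_k\,\E[\varphi_i\vin_k].
\]
By Lemma~\ref{l.even} and \eqref{e.sums}, the first sum becomes $L_i(y)$ plus a term $\prec\lambda(d)$. In the second sum, each cumulant is an odd function of the spins in $\Lambda_{2r}$, bounded by $CT^2\theta_k\theta_m$. In the third, each bracket is an odd function of the spins in $\Lambda_{2r+2\ell_k}$, and is $\prec T^*\theta_k$. By Lemma~\ref{l.odd} and \eqref{e.sums}, both sums contribute terms $\prec T^*\ell^{2b}(\ell/d)^{1/8}$.
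\end{proof}

\subsection{The conditional covariance matrix}\label{ss.cov}

For $S\subset I$, let $\varphi_S=(\varphi_i)_{i\in S}$. We write $\|\cdot\|$ for the operator norm. The norm of a covariance matrix is at most the sum of the norms of its diagonal blocks, for any partition of the indices.

\begin{lemma}\label{l.cov}
Let $\ell\le t\le s$, and let $S$ be a set of wavelets of size $\ell$ with centers in $\Lambda_{t/2}$. Then
\[
\|\Cov(\varphi_S\mid y,\F_t)\|\prec T^*\bigl(1+\ell^{4b}(t/\ell)^{7/4}\bigr).
\]
\end{lemma}

\begin{proof}
For $t\le2T^2\ell$, bound the norm by the trace. For larger $t$, put $t'=t/T$. Suppose that a bound $\prec N(t')$ holds at scale $t'$, for all centers and all $\ell$-designs. We show that at scale $t$ one may take
\begin{equation}\label{e.recursion}
N(t)=N(t')+(t/\ell)^2\lambda(t'/2)^2+1 .
\end{equation}
This proves the lemma. Indeed, at most $1/\eps$ iterations are needed, each changes the constants in $\prec$ but adds no power of $T$, and
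\[
(t/\ell)^2\lambda(t'/2)^2\le CT^*\bigl(\ell^{2b}+\ell^{4b}(t/\ell)^{7/4}\bigr).
\]

\emph{Removing the large wavelets.} Let $y^\circ$ consist of the observations of size less than $t'/2$. Let $\pi$ and $\pi^\circ$ be the conditional laws of the spins given $(y,\F_t)$ and $(y^\circ,\F_t)$. Then $d\pi/d\pi^\circ$ is proportional to $e^{H}$, where the sum \eqref{e.H} is restricted to $\ell_k\ge t'/2$. For these wavelets, $\sum_k\rho_k\theta_k\le CT^4t^b\le CT^{-25}$, because $t\le T^{-100}$.

Let $E$ be the event that $|\vin_k|\le T\theta_k$ for all of them. If all $|\tilde y_k|\le CT$, then $|H|\le1$ on $E$. Both $\pi(E^c)$ and $\pi^\circ(E^c)$ are conditional probabilities of $E^c$, so they are $\prec\ell$. It follows that $\sup_Ed\pi/d\pi^\circ\prec1$. With $m=\pi^\circ(\varphi_S)$, we have
\[
\|\Cov_\pi(\varphi_S)\|\le\Bigl(\sup_E\frac{d\pi}{d\pi^\circ}\Bigr)\|\Cov_{\pi^\circ}(\varphi_S)\|+\pi\bigl(|\varphi_S-m|^2\,1_{E^c}\bigr),
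\]
and the last term is $\prec1$. So we may assume that $y=y^\circ$.

\emph{Splitting into independent squares.} Cover $\Lambda_{t/2}$ by a grid of cells $\Lambda(z,t'/2)$. Color the cells with $16$ colors, so that the squares $\Lambda(z,t')\subset\Lambda_t$ of one color are at least $2t'$ apart. It suffices to treat the wavelets of $S$ centered in cells of one color. Let $\G$ be generated by $y$ and by the spins outside all the squares $\Lambda(z,t')$ of that color. Then
\[
\Cov(\varphi_S\mid y,\F_t)=\E[\Cov(\varphi_S\mid\G)\mid y,\F_t]+\Cov(\E[\varphi_S\mid\G]\mid y,\F_t).
\]
No observed wavelet meets two of the squares, so they are conditionally independent given $\G$. Thus $\Cov(\varphi_S\mid\G)$ is block diagonal, and each block is a conditional covariance given $(y,\F(z,t'))$. Its norm is $\prec N(t')$.

The trace of the second matrix is at most
\[
\sum_{i\in S}\E\bigl[(\E[\varphi_i\mid\G]-L_i(y))^2\bigm|y,\F_t\bigr].
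\]
Since $\G$ is contained in the $\sigma$-field of $(y,\F(x_i,t'/2))$, Lemma~\ref{l.mean} shows that this is $\prec(t/\ell)^2\lambda(t'/2)^2$. This proves \eqref{e.recursion}.
\end{proof}

\subsection{Closing the induction (proof of Proposition~\ref{pr.P})}

Let $\ell_{\min}\le R\le R_0$, and assume $(P_{R'})$ for $\ell_{\min}\le R'\le R/2$. This assumption is empty when $R<2\ell_{\min}$. We prove $(P_R)$, provided that $R_0$ is small. Fix a design, a center $x$ and a function $F$ as in $(P_R)$.

For each size $\ell$, put $s_\ell=R\ell^{100\eps}$. Call $\ell$ \emph{fine} if $s_\ell\ge2\ell^{1-\eps}$, and \emph{coarse} otherwise. A fine size satisfies $\ell\le R^{1+101\eps}$ and $s_\ell\le R/2$, so \eqref{e.standing} holds for the pair $(\ell,s_\ell)$. Let $B$ consist of the coarse wavelets meeting $\Lambda_R$, together with the fine wavelets $k$ such that
\[
|x_k-x|_\infty\le R/2-R\ell_k^{\eps}.
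\]
No wavelet outside $B$ meets $\Lambda_{R/8}$. So $\E[F\mid y',\F_R]=0$ when $B$ is switched off. We reveal $B$ and bound the quadratic variation.

\emph{Coarse stages.} Split with respect to $\Lambda_R$. As $|F|\le1$, the rate \eqref{e.rate} is at most $\sum_k\rho_k^2\,\E[(\vin_k)^2\mid y',\F_R]$. For these stages, use the notation $\prec$ with $\ell=s=R^2$, so that $T=R^{-2\eps}$. Every coarse size is at least $cR/T^*$. Their total contribution is therefore
\[
\prec T^2\sum_k\rho_k^2\theta_k^2\le CT^*R^{2b}\le CR^{1/2+\gamma}.
\]

\emph{The stage of a fine size $\ell$.} Now use $\prec$ with the pair $(\ell,s_\ell)$. Let $B_\ell$ be the set of wavelets of $B$ of size $\ell$. By the Cauchy--Schwarz inequality, the rate is at most
\[
\ell^{2b}\,\|\Cov(\varphi_{B_\ell}\mid y',\F_R)\| .
\]
Partition $B_\ell$ into $O(T^{200})$ nonempty sets $S$, each with centers in a square $\Lambda(z,s_\ell/2)$.

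At this stage, every observed wavelet of size less than $\ell$ lies outside $B$. By the definition of $B$, its center is at distance at least $(1-2^{-\eps})R\ell^\eps$ from all centers in $B_\ell$. This exceeds $3s_\ell$ when $R_0$ is small, so the wavelet does not meet $\Lambda(z,s_\ell)$. By \eqref{e.H}, such wavelets do not affect conditional laws given $\F(z,s_\ell)$. Hence Lemmas~\ref{l.mean} and~\ref{l.cov} apply in $\Lambda(z,s_\ell)$, which is contained in $\Lambda_R$.

Let $\G$ be generated by $y'$ and $\F(z,s_\ell)$. The same decomposition of the covariance as above gives
\begin{align*}
\|\Cov(\varphi_S\mid y',\F_R)\|&\le\E\Bigl[\|\Cov(\varphi_S\mid\G)\|+\sum_{i\in S}(\E[\varphi_i\mid\G]-L_i(y'))^2\Bigm|y',\F_R\Bigr]\\
&\prec T^*\bigl(1+\ell^{4b}(R/\ell)^{7/4}\bigr).
\end{align*}
The contribution of the stage is thus
\begin{equation}\label{e.key}
\prec T^*\bigl(\ell^{2b}+\ell^{6b-7/4}R^{7/4}\bigr)\le2\ell^\gamma R^{1/2}.
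\end{equation}
This is where the induction uses $b>7/24$.

\emph{Conclusion.} Summing over the stages, the total quadratic variation is at most $CR^{1/2+\gamma}$, except on an event of probability at most
\[
CR^{-C}\exp(-cR^{-2\eps})+\sum_{\ell\le R}C\ell^{-C}\exp\bigl(-cR^{-\eps}\ell^{-100\eps^2}\bigr).
\]
By \eqref{e.expmart}, the probability in $(P_R)$ is at most this quantity plus $2\exp(-cR^{-\gamma})$. None of the constants depends on $I$ or on $R_0$, and $\eps<\gamma$. So the total is at most $\exp(-R^{-\eps})$ when $R_0$ is small. \qed

\subsection{Proof of Proposition~\ref{pr.linear}}

Take $s=T^{-100}$. For small $\ell$ we have $s\le R_0$, so \eqref{e.standing} holds by Proposition~\ref{pr.P}. Lemma~\ref{l.mean} with $d=s$ gives
\[
\E[\varphi_i\mid y]-L_i(y)\prec T^*\ell^{2b+1/8}.
\]
The exceptional probability decays faster than any power of $\ell$. The second moment of the left side is therefore at most $CT^*\ell^{4b+1/4}$. \qed

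\section{Other settings}

\begin{enumerate}
\item Let $\Phi_\Omega$ be the field of \cite{CGN1} in a domain $\Omega$, with plus or free boundary conditions. Suppose that $U\subset\Lambda(x,r)$ and $\Lambda(x,2r)\subset\Omega$. By \eqref{e.ratio} below, the law of $\Phi_\Omega$ in $U$ has a density with respect to that of $\Phi_U$ which is bounded above and below. So Theorem~\ref{th.main} holds for $\Phi_\Omega+\Gamma$, with the same reference field $\bar Y$.

\item The entropy bound uses only a lower bound on the variance of the noise. It holds for every independent centered Gaussian field with $\Var\Gamma(f)\ge c\|f\|^2_{H^{-\alpha}}$ for some $\alpha<7/12$.

\item Our results concern the planar nearest-neighbor limit only. For an order parameter of dimension $\Delta_\sigma$ in $\R^d$, the heuristic of the introduction puts the threshold of the cubic statistic at $(d+4\Delta_\sigma)/6$. We have not proved this for any other model.
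\end{enumerate}

\appendix

\section{Influence of boundary conditions}\label{app}

We prove Proposition~\ref{pr.ising}. Write $\langle\cdot\rangle_D^\zeta$ for the Ising measure in $D$ with boundary spins $\zeta$. We use monotonicity in $\zeta$, and Griffiths' comparison inequality
\begin{equation}\label{e.griffiths}
\Bigl|\Bigl\langle\prod_{x\in A}\sigma_x\Bigr\rangle_D^\zeta\Bigr|\le\Bigl\langle\prod_{x\in A}\sigma_x\Bigr\rangle_D^+ .
\end{equation}

\subsection{Exponential moments (proof of \eqref{B1})}
Expanding the exponential and using \eqref{e.griffiths},
\[
\langle e^{\pm\lambda\Phi^a(f)}\rangle_{\Lambda_r}^\zeta\le\bigl\langle\exp(\lambda r^{-15/8}\Phi^a(1_{\Lambda_r}))\bigr\rangle_{\Lambda_r}^+ .
\]
The right side is bounded by \cite[Proposition~3.5]{CGN1}.

\subsection{Mixing (proof of \eqref{B2})}
Let $Z(\xi,\zeta)$ be the partition function of $\Lambda_R\setminus\Lambda_r$ with inner spins $\xi$ and outer spins $\zeta$. For $\zeta\ge\zeta'$, the ratio $Z(\xi,\zeta)/Z(\xi,\zeta')$ is the expectation of an increasing function, so it increases with $\xi$. The same holds with the roles of $\xi$ and $\zeta$ exchanged. Therefore
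\[
1\le\frac{Z(\xi,\zeta)Z(-,-)}{Z(\xi,-)Z(-,\zeta)}\le\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}=p^{-2},\qquad p:=\frac{Z(+,-)}{Z(+,+)} .
\]
It follows that for every event $A$ of the spins in $\Lambda_r$,
\begin{equation}\label{e.ratio}
p^4\,\P[A]\le\P[A\mid\F_R]\le p^{-4}\,\P[A].
\end{equation}
By the Edwards--Sokal coupling, $p$ is the probability, for the wired FK measure in the annulus, that no open path joins the two boundaries. The crossing estimates of \cite{DHN} give $p\ge c$ for $R\ge2r$, and quasi-multiplicativity of the one-arm probability. The one-arm probability to lattice distance $n$ is comparable to $n^{-1/8}$ (see \cite{DHN} and \cite[Lemma~B.3]{CGN1}). Thus $1-p\le C(r/R)^{1/8}$, and \eqref{B2} follows.

\subsection{Quadratic observables (proof of \eqref{B3})}
For $R\le6r$, use \eqref{B1}. Otherwise, let $u,v\in\Lambda_r$, and put
\[
G=\langle\sigma_u\sigma_v\rangle^+_{\Lambda_{R/3}}-\E[\sigma_u\sigma_v\mid\F_{R/3}].
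\]
This is a function of the spins in $\Lambda_{R/2}$, and it is nonnegative by \eqref{e.griffiths}. Applying \eqref{B2} to $G$ gives
\[
|\E[\sigma_u\sigma_v\mid\F_R]-\E[\sigma_u\sigma_v]|\le C\bigl(\langle\sigma_u\sigma_v\rangle^+_{\Lambda_{R/3}}-\E[\sigma_u\sigma_v]\bigr).
\]
By \cite[Theorem~1.1]{CHI15} and the explicit formula given there, $c_*^2a^{-1/4}\langle\sigma_u\sigma_v\rangle^+_{\Lambda_{R/3}}$ converges to a function of the form $|u-v|^{-1/4}(1+O(|u-v|/R))$. It is dominated by $C(a+|u-v|)^{-1/4}$. Sum over $u$ and $v$. As $a\searrow0$, uniformly in $f$ and $g$, the upper limit of the left side of \eqref{B3} is at most
\[
Cr^{-15/4}R^{-1}\int_{\Lambda_r}\int_{\Lambda_r}|u-v|^{3/4}\,du\,dv\le Cr/R .
\]

\subsection{Wavelet coefficients (proof of \eqref{B4})}
After rescaling, we must bound $\langle\Phi^a(\psi)\rangle_{\Lambda_K}^\zeta$ uniformly in $\zeta$, for large $K$. Here $\psi$ is one of finitely many continuous functions supported in $\Lambda_1$, orthogonal to the polynomials of degree less than $M:=\lfloor2/\eps\rfloor+1$. Put $r=\sqrt K$.

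\subsubsection{Reduction to boundedly many boundary arcs}
Explore the spin interfaces that start on $\partial\Lambda_K$, using a fixed turning rule. Stop each one when it ends on $\partial\Lambda_K$ or reaches $\Lambda_{2r}$. The unexplored component $D$ of the origin is simply connected and contains $\Lambda_r$. Conditionally on the exploration, it carries an Ising model with plus and minus boundary arcs. The number of sign changes is at most the number of interfaces that reached $\Lambda_{2r}$.

The probability that more than $2n$ interfaces cross $\Lambda_{K/2}\setminus\Lambda_{2r}$ is at most $C_n(r/K)^{\alpha_n}$, with $\alpha_n\to\infty$. This follows from the crossing estimates of \cite{CDH}; see \cite{KS}, and \cite{Wu} for the exact exponents. The bound is uniform in $\zeta$ by \eqref{e.ratio}. Fix $n$ with $\alpha_n\ge2/\eps$. By \eqref{B1}, the domains with more than $2n$ sign changes contribute $O(K^{-1/\eps})$.

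It remains to prove the following. For every sequence of simply connected discrete domains $\Lambda_r\subset D_a\subset\Lambda_K$, with boundary conditions $\zeta_a$ having at most $2n$ sign changes,
\begin{equation}\label{e.smooth}
\limsup_{a\searrow0}|\langle\Phi^a(\psi)\rangle_{D_a}^{\zeta_a}|\le Cr^{-M},
\end{equation}
with $C$ independent of the sequence and of $K$.

\subsubsection{The limiting magnetization}
Pass to a subsequence along which $D_a$ converges to a domain $D$ in the Carath\'eodory sense, and the points of sign change converge to prime ends $b_1,\dots,b_{2m}$ of $D$.

Suppose first that these are distinct. By \cite[Theorem~1.3]{CHI21}, the function $a^{-1/8}\langle\sigma_z\rangle_{D_a}^{\zeta_a}$ converges locally uniformly. By \cite{CHI15} and \cite[Corollary~5.10]{CI}, the limit is, up to sign and a universal factor,
\begin{equation}\label{e.profile}
\operatorname{rad}(z,D)^{-1/8}\,h(z),\qquad h(z)=\frac{\Pf\bigl[\cos(\pi\omega_{jk}(z))/(b_j-b_k)\bigr]}{\Pf\bigl[1/(b_j-b_k)\bigr]} .
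\end{equation}
Here $\operatorname{rad}$ is the conformal radius, the $b_j$ are written in a half-plane coordinate, and $\omega_{jk}(z)$ is the harmonic measure of the interval between $b_j$ and $b_k$. For $m=0$ we set $h=1$. By \eqref{e.griffiths}, $|h|\le1$.

If some of the limit points coincide, place a short arc around each limit point. Making all these arcs plus, or all minus, gives upper and lower bounds for the magnetization, to which \eqref{e.profile} applies. Now shrink the arcs. Each one either moves a single marked point continuously or makes two adjacent marked points collide. In a collision, the corresponding entry dominates both Pfaffians and its cosine tends to $1$, so the pair drops out. The two bounds therefore have the same limit, which is again of the form \eqref{e.profile}, with $m\le n$.

\subsubsection{Uniform smoothness}
Let $w$ map $D$ conformally onto the unit disc, with $w(0)=0$, and let $\beta_j$ be the image of $b_j$. The angle $\pi\omega_{jk}$ equals $\pm(\arg(1-\bar\beta_jw)-\arg(1-\bar\beta_kw))$ plus a constant. Each index occurs exactly once in each term of a Pfaffian. Consequently
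\[
h\cdot\prod_{j=1}^{2m}|1-\bar\beta_jw|
\]
is a polynomial in $w$ and $\bar w$ of degree at most $2m$. It is bounded by $2^{2m}$ on the disc, so its coefficients are bounded in terms of $n$. Hence the derivatives of $h$ on $\{|w|\le1/2\}$ are bounded, uniformly in the marked points.

We have $\operatorname{rad}(z,D)^{-1}=|w'(z)|/(1-|w(z)|^2)$. Since $D$ contains the disc of radius $r$, the Cauchy and Koebe estimates show that on $\Lambda_1$ we have $|w|\le1/2$, and that the $k$th derivatives of $w$ and $\log w'$ are $O(r^{-k})$ for $k\ge1$. So the derivatives of order $M$ of the function \eqref{e.profile} are $O(r^{-M})$ on $\Lambda_1$. Subtracting its Taylor polynomial, to which $\psi$ is orthogonal, proves \eqref{e.smooth}. As $r^{-M}\le K^{-1/\eps}$, this proves \eqref{B4}. \qed

\end{document}
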